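\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ran}{\mathsf{r}}
\newcommand{\src}{\mathsf{s}}
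\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lin}{Lin}

\title[Groupoid homology and finiteness properties]{Ample groupoid homology and finiteness properties of topological full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the topological full group of a purely infinite minimal ample groupoid with finitely generated $\H_0$ is of type $\FP_n$. The criterion is that groupoid homology, with coefficients coming from presheaves, commutes with products in a range of degrees. For a group acting on the Cantor set this becomes a geometric condition on the sets where configurations of a subshift disagree. The criterion also proves the conjecture of Belk and Zaremsky on the finiteness properties of twisted Brin--Thompson groups.
\end{abstract}

\maketitle

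\section{Introduction}

The topological full group $\F(G)$ of an ample groupoid $G$ with compact unit space consists of the compact open bisections with full source and range. Since the work of Matui \cite{Mat12, Mat15}, a guiding aim of groupoid homology has been to read off the structure of this group from $G$. For the homology of $\F(G)$ this was achieved by Li \cite{Li25}, for minimal groupoids with comparison, using constant coefficients. We show that homology with coefficients in modules, in the Tor picture of \cite{BDGW23, Li25, Mil23}, determines the homological finiteness properties of $\F(G)$ as well.

A group is of type $\FP_n$ if its trivial module has a free resolution which is finitely generated in degrees at most $n$. For $n \geq 2$ it is of type $\mathrm F_n$ exactly when it is also finitely presented. Purely infinite minimal groupoids are the main source of infinite simple groups with these properties. Type $\mathrm F_\infty$ is known for the Higman--Thompson groups \cite{Bro87}, the Brin--Thompson groups \cite{FMWZ13} and the full groups of one-sided shifts of finite type \cite{Mat15}, and full groups gave the first simple groups separating the properties $\mathrm F_n$ \cite{SWZ19}. For $n=1$ there is a general theory, due to Nekrashevych \cite{Nek19}. For $n \geq 2$ the general results known to us, such as \cite{Li21}, are sufficient conditions which need a combinatorial model of $G$. We give a necessary and sufficient condition which needs no model.

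Let $\cC$ be the category of non-empty compact open subsets of $G^0 \times \N$ and embeddings between them given by bisections. The assignment $L \colon U \mapsto C(U,\Z)$ is a module over $\cC$, and each presheaf $N$ of abelian groups on $\cC$ sheafifies to a $G$-module $N^\sharp$.

\begin{thmx}[Theorem \ref{main}]\label{A}
Let $G$ be a purely infinite minimal ample groupoid whose unit space is a Cantor set, and let $n \geq 1$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\F(G)$ is of type $\FP_n$ and $\H_0(G)$ is finitely generated.
\item[(ii)] The $\cC$-module $L$ is of type $\FP_n$.
\item[(iii)] For every family of presheaves $N_j$, the map
\[ \H_i\big(G; (\textstyle\prod_j N_j)^\sharp\big) \to \prod_j \H_i(G; N_j^\sharp) \]
is bijective for $i<n$ and surjective for $i = n$.
\end{enumerate}
\end{thmx}

It follows that (i) is Morita invariant and passes to products of groupoids, and that in homological dimension $d$ it holds for all $n$ once it holds for $n = d+1$ (Corollary \ref{permanence}).

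For group actions we can make the criterion geometric. Given a subshift over a group $H$ and a finite set $T$ of at least two of its configurations, the \textit{disagreement set} $D(T) \subseteq H$ is the set of sites at which these configurations are not all equal.

\begin{thmx}[Theorem \ref{actions}]\label{B}
Let a group $H$ act on a Cantor set $X$ so that $G = H \ltimes X$ is purely infinite and minimal, and let $n \geq 1$. Then $\F(G)$ is of type $\FP_n$ and $\H_0(G)$ is finitely generated if and only if
\begin{enumerate}
\item[(a)] $H$ is of type $\FP_n$,
\item[(b)] $\H_i(H; C(X,\Z))$ is finitely generated for $0 \leq i \leq n$, and
\item[(c)] the action is conjugate to a subshift whose disagreement sets are uniformly coarsely $(n-2)$-acyclic.
\end{enumerate}
\end{thmx}

For $n=1$, condition (c) is Nekrashevych's expansivity. For $n=2$ it asks for a constant $R$ such that the sites where any two configurations differ are connected by steps of length at most $R$. By the comparison theorem of \cite{LMW26} (see also \cite{ET26}), Theorem \ref{B} applies to every minimal amenable Cantor action of a countable non-amenable group.

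Our second application concerns the twisted Brin--Thompson group $SV_H$, a simple group built from a faithful action of $H$ on a set $S$. Belk and Zaremsky conjectured a characterisation of when it is of type $\mathrm F_n$ \cite[Conjecture H]{BZ22}. Their sufficient condition requires finitely many orbits on subsets of every finite size. Zaremsky \cite{Zar24} proved the case $n=2$, obtained the necessary conditions for all $n$ from the theory of wreath products \cite{BCK15}, and left sufficiency for $n \geq 3$ open. See \cite{FWZ26} for a recent extension of the construction.

\begin{thmx}[Theorem \ref{twisted}]\label{C}
Let $H$ act faithfully on a non-empty countable set $S$ and let $n \geq 1$. Then $SV_H$ is of type $\FP_n$ if and only if, for $0 \leq k \leq n$, there are finitely many orbits of $k$-element subsets of $S$ and their stabilisers are of type $\FP_{n-k}$. It is of type $\mathrm F_n$ if and only if in addition $H$ is of type $\mathrm F_n$.
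\end{thmx}

The conjecture was first stated with stabilisers of type $\mathrm F_{n-k}$. Theorem \ref{C} proves the open implication in that form, and shows that type $\FP_{n-k}$ is the exact condition.

The method is to treat disjoint union as a commutative multiplication, as in Li's category of bisections \cite{Li25}, and to resolve the trivial modules of all the full groups $\F(U)$ at once by a free differential graded algebra. This is a version of Tate's construction \cite{Tat57}. Its linearisation is a cotangent complex in the sense of \cite{Qui70}, and we compare the two by a Hurewicz argument of the kind used there and in \cite{GKRW18}. The main new point is that this cotangent complex is simply $L$. Finiteness then comes from a descending link argument in the manner of \cite{Bro87}, which has to be run only once for all groupoids.

\section{Modules over the embedding category}

Throughout, $G$ is an ample groupoid, not necessarily Hausdorff or effective, with range map $\ran$, source map $\src$ and unit space a Cantor set $X$. We assume that $G$ is \textit{purely infinite and minimal}: for all non-empty clopen sets $U, V \subseteq X$, some compact open bisection has source $U$ and range contained in $V$. We follow \cite{Mil23} for the abelian group $\Z[Y]$ of a space $Y$ and for the ring $\Z[G]$. For a right $\Z[G]$-module $M$ we put $\H_*(G;M) = \Tor^{\Z[G]}_*(M,\Z[X])$.

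\begin{defn}[Embedding category]
Let $\cG$ be the product of $G$ with the full equivalence relation on $\N$. Its unit space is $\Omega = X \times \N$, and we identify $X$ with $X \times \{0\}$. The objects of $\cC$ are the non-empty compact open subsets of $\Omega$. A morphism $f \colon V \to U$, or \textit{embedding}, is a compact open bisection of $\cG$ with $\src(f) = V$ and $\ran(f) \subseteq U$. It is \textit{proper} if $\ran(f) \neq U$. We write $\F(U)$ for the automorphism group of $U$ and $[U]$ for its class in $\H_0(G)$.
\end{defn}

Thus $\F(X) = \F(G)$, and $\F(V) \leq \F(U)$ when $V \subseteq U$. The following facts are standard.

\begin{lem}\label{basics}
\leavevmode
\begin{enumerate}
\item There is a proper embedding from any object to any object.
\item The map $U \mapsto [U]$ is a bijection from isomorphism classes to $\H_0(G)$.
\item $\F(U)$ acts transitively on the proper embeddings $V \to U$, and each of these factors through $X$.
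\item If $U = U_1 \cup U_2$ and $U_1 \cap U_2 \neq \emptyset$, then $\F(U_1)$ and $\F(U_2)$ generate $\F(U)$.
\item If one of the groups $\F(U)$ is finitely generated, then all of them are.
\end{enumerate}
\begin{proof}
For (1), split the target into sufficiently many pieces. For (2) we use Cuntz's argument \cite{Cun81}. Under disjoint union the isomorphism classes form a commutative semigroup in which, by (1), every equation $a+x=b$ has a solution. It is therefore a group. Sending $\chi_U$ to the isomorphism class of $U$ defines a homomorphism from $\H_0(G) = \Z[X]/\langle \chi_{\src(f)} - \chi_{\ran(f)} \rangle$ to this group, which is inverse to $U \mapsto [U]$.

(3) By (2), the images of two proper embeddings $V \to U$ have isomorphic complements. Such a complement contains a set of class $[X]-[V]$, whose union with the image is isomorphic to $X$.

(4) Let $\Gamma$ be the subgroup generated, assume $U_1 \neq U$, and let $W \subsetneq U$ be clopen. After moving $W$ by $\F(U_1)$ if necessary, it misses part of $U_2$. An element of $\F(U_2)$ then moves $W \cap U_2$ onto a proper subset of $U_1 \cap U_2$, and hence $W$ onto a proper subset of $U_1$. By (3), $\Gamma$ is therefore transitive on the proper embeddings $U \setminus U_1 \to U$. It contains the stabiliser $\F(U_1)$ of the inclusion, so $\Gamma = \F(U)$.

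(5) Partition an object $V$ into three pieces of classes $[V]-[U]$, $2[U]-[V]$ and $[V]-[U]$. This writes $V$ as a union of two overlapping copies of $U$.
\end{proof}
\end{lem}

\begin{defn}[Modules and presheaves]
A \textit{$\cC$-module} is a covariant functor from $\cC$ to abelian groups, and a \textit{presheaf} is a contravariant one. The representable modules $P_V = \Z[\cC(V,-)]$ and presheaves $N_W = \Z[\cC(-,W)]$ satisfy $N \otimes_\cC P_V = N(V)$ and $N_W \otimes_\cC M = M(W)$. A module is \textit{free} if it is a direct sum of modules $P_V$, and of \textit{type $\FP_n$} if it has a free resolution which is finitely generated in degrees at most $n$. The module $L$ is given by $L(U) = \Z[U]$, with embeddings acting through extension by zero.
\end{defn}

The usual consequences of Schanuel's lemma \cite[Chapter I]{Bie81} hold for $\cC$-modules with the same proofs. If $C_m \to \dots \to C_0 \to M \to 0$ is exact and the $C_i$ are of type $\FP_\infty$, then $M$ is of type $\FP_m$, and it is of type $\FP_{m+1}$ if and only if the kernel in $C_m$ is finitely generated. A module with a resolution whose $k$th term is of type $\FP_{n-k}$ for $k \leq n$ is of type $\FP_n$.

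For a presheaf $N$ and a finite partition $\cQ$ of $X$ into non-empty clopen sets, put $N(\cQ) = \bigoplus_{q \in \cQ} N(q)$. Restriction to finer partitions gives a direct system, and we set $N^\sharp = \varinjlim_\cQ N(\cQ)$. For the constant presheaf, $\Z^\sharp = \Z[X]$.

\begin{prop}\label{tor}
For each presheaf $N$, the group $N^\sharp$ is naturally a right $\Z[G]$-module, and $\Tor^\cC_*(N,L) \cong \H_*(G;N^\sharp)$ naturally in $N$.
\begin{proof}
A left $\Z[G]$-module $B$ defines a $\cC$-module by $L_B(\bigsqcup_i U_i \times \{i\}) = \bigoplus_i \chi_{U_i} B$. The functor $B \mapsto L_B$ is exact, preserves direct sums and sends $\Z[X]$ to $L$. We have $L_{\Z[G]}(U) = \Z[\ran^{-1}(U) \cap \src^{-1}(X)]$. By \cite[Lemma 2.4]{Mil23}, this group is generated by the indicators of compact open bisections, subject only to additivity over disjoint unions. Hence $f \mapsto \chi_f$ gives an isomorphism
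\begin{equation}\label{flat}
\varinjlim_\cQ \bigoplus_{q \in \cQ} P_q \cong L_{\Z[G]},
\end{equation}
where the connecting maps send an embedding to the sum of its restrictions. So $L_{\Z[G]}$ is flat and $N \otimes_\cC L_{\Z[G]} = N^\sharp$, which gives the module structure. If $B_\bullet \to \Z[X]$ is a free resolution, then $L_{B_\bullet} \to L$ is a flat resolution and $N \otimes_\cC L_{B_\bullet} = N^\sharp \otimes_{\Z[G]} B_\bullet$.
\end{proof}
\end{prop}

\begin{cor}\label{BE}
Conditions (ii) and (iii) of Theorem \ref{A} are equivalent. They imply that $\H_i(G)$ is finitely generated for $i \leq n$.
\begin{proof}
The equivalence is the Bieri--Eckmann criterion \cite[Theorem 1.3]{Bie81}, whose proof carries over. The map $(\prod_j N_j) \otimes_\cC M \to \prod_j (N_j \otimes_\cC M)$ is bijective for finitely generated free $M$. It is surjective for all families exactly when $M$ is finitely generated, as one sees by taking a copy of $N_W$ for every element of every $M(W)$. Now shift dimensions. For the last claim, take $N = \Z$ in Proposition \ref{tor}.
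\end{proof}
\end{cor}

The next lemma lets us ignore modules on which proper embeddings act as zero.

\begin{lem}\label{torsion}
Let $P_\bullet \to L$ be a free resolution which is finitely generated in degrees at most $m$, where $m \geq -1$, and let $Y = \operatorname{coker}(P_{m+2} \to P_{m+1})$. Suppose that $Y$ has a finitely generated submodule $Y'$ such that all proper embeddings act as zero on $Y/Y'$. Then $Y$ is finitely generated.
\begin{proof}
For a module $M$, let $\overline M(U)$ be the quotient of $M(U)$ by the images of all proper embeddings. Then $\overline M(U) = I_U \otimes_\cC M$, where $I_U$ is the quotient of $N_U$ by the span of the proper embeddings. As $I_U^\sharp = 0$, Proposition \ref{tor} shows that $\overline P_\bullet$ is exact in every degree. It is a non-negative complex of projective modules over the groupoid of isomorphisms of $\cC$, so it splits. Thus $\overline Y$ is a direct summand of $\overline P_m$, or is zero if $m=-1$. Its quotient $Y/Y'$ is therefore finitely generated.
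\end{proof}
\end{lem}

The groupoid $G$ is \textit{expansive} if some finite set of compact open bisections generates, under products and inverses, a basis for its topology. We use two results in degree one. If $G$ is expansive with infinite orbits, then the normal subgroup $\mathbf A(G) \leq \F(G)$ generated by $3$-cycles of disjoint clopen sets is finitely generated \cite[Theorem 1.2]{Nek19}. For minimal groupoids with comparison, which include ours, there is an exact sequence $\H_0(G) \otimes \Z/2 \to \F(G)_{\mathrm{ab}} \to \H_1(G) \to 0$ \cite[Corollary E]{Li25}.

\begin{prop}\label{degree one}
If $L$ is of type $\FP_1$, then $G$ is expansive and $\F(G)$ is finitely generated.
\begin{proof}
Choose a finite presentation $\bigoplus_j P_{W_j} \to \bigoplus_i P_{V_i} \to L \to 0$ with generators $\chi_{V_i}$, where $V_i, W_j \subseteq X$ and $V_1 = X$. The $j$th relation is a sum $\sum_k c_{jk} f_{jk}$ of embeddings into $W_j$, with $\sum_k c_{jk} \chi_{\ran(f_{jk})} = 0$. Let $\cS$ be the inverse monoid generated by the $f_{jk}$ and the sets $X \setminus \ran(f_{jk})$.

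Let $T$ be either a single point $(x)$, or a pair $(x,y)$ of distinct points such that every $b \in \cS$ with $x \in \src(b)$ has $y \in \src(b)$. Let $N(U)$ be free abelian on the tuples $\mathbf g$ of arrows of $\cG$ whose sources are $T$ and whose ranges are distinct points of $U$. This is a presheaf, where $f$ sends $\mathbf g$ to $f^{-1}\mathbf g$ if that is defined and to $0$ otherwise. Put $\varphi(\mathbf g) = 1$ if some element of $\cS$ contains every entry of $\mathbf g$, and $\varphi(\mathbf g) = 0$ otherwise.

When $f_{jk}^{-1} \mathbf g$ is defined, $\varphi$ takes the same value on it as on $\mathbf g$. If $\varphi(\mathbf g) = 1$, the assumption on $T$ implies that $\ran(f_{jk})$ contains all or none of the ranges of $\mathbf g$. So for $\mathbf g \in N(W_j)$ with first entry $g_1$ we have
\[ \varphi\Big(\sum_k c_{jk} f_{jk}^{-1} \mathbf g\Big) = \varphi(\mathbf g) \sum_k c_{jk} \chi_{\ran(f_{jk})}(\ran(g_1)) = 0. \]
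Hence $\varphi$ descends from $\bigoplus_i N(V_i)$ to $N \otimes_\cC L$, and $\varphi(T \otimes \chi_X) = 1$.

If $T$ is a pair, then $N^\sharp = 0$ and so $N \otimes_\cC L = 0$. There are therefore no such pairs, and by compactness the idempotents of $\cS$ form a basis for $X$. If $T = (x)$ and $g$ is an arrow with source $x$ lying in a compact open bisection $f$, then $g \otimes \chi_X = g \otimes \chi_{\ran(f)} = x \otimes \chi_{\src(f)} = x \otimes \chi_X$. So $\varphi(g) = 1$, and $\cS$ covers $G$. Thus $\cS$ is a basis and $G$ is expansive.

By Corollary \ref{BE} and the results quoted above, it remains to see that $\F(G)/\mathbf A(G)$ is abelian. Partition $X$ into five pieces. By Lemma \ref{basics}(4), the elements supported on two pieces generate $\F(G)$. Any two of them, $g$ and $h$, are supported on a common proper clopen set, which some $3$-cycle $a$ moves off itself. Then $aga^{-1}$ commutes with $h$.
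\end{proof}
\end{prop}

\section{Tiling algebras}

\begin{defn}[Tiling algebra]
Consider a set of generators $e$, each with a \textit{shape} $V_e \in \cC$ and a \textit{degree} $|e| \geq 0$. A \textit{tile} in $U$ is a symbol $fe$ with $f \in \cC(V_e,U)$. It has degree $|e|$ and support $\ran(f)$. A \textit{tiling} of $U$ is a finite set of tiles whose supports partition $U$. Let $A(U)$ be the graded abelian group generated by the ordered tilings $t_1 \cdots t_k$ of $U$, subject to $tt' = (-1)^{|t||t'|} t't$, and put $A(\emptyset) = \Z$. The tilings form a basis up to sign. Isomorphisms in $\cC$ act on these groups, and concatenation gives products $A(U) \otimes A(V) \to A(U \sqcup V)$. Let $\epsilon \colon A(U) \to \Z$ send tilings of degree zero to $1$ and all others to $0$.

A \textit{tiling algebra} is such an $A$ with a differential $d$ of degree $-1$ which commutes with isomorphisms, satisfies the graded Leibniz rule and has $\epsilon d = 0$. It is \textit{$m$-acyclic} if each augmented complex $A(U) \to \Z \to 0$ is exact in degrees $-1, \dots, m$, and \textit{acyclic} if this holds for all $m$.
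\end{defn}

The differential is determined by the elements $de \in A(V_e)$. Given a cycle $z \in A(V)$ with $\epsilon(z) = 0$, we may adjoin a generator $e$ of shape $V$ with $de = z$. Working one degree at a time, we can embed any $(m-1)$-acyclic tiling algebra in an acyclic one by adjoining generators of degree at least $m+1$.

\begin{defn}[Linearisation]
Let $\Lin A = \bigoplus_e P_{V_e}$, so that $\Lin A(U)$ is the graded free abelian group on the tiles in $U$. Define $\delta \colon A(U) \to \Lin A(U)$ by
\[ \delta(t) = t \text{ for a tile } t, \qquad \delta(ab) = \epsilon(b)\delta(a) + \epsilon(a)\delta(b), \]
and define $\partial$ on $\Lin A$ by $\partial t = \delta(dt)$. The Leibniz rule gives $\partial\delta = \delta d$, and hence $\partial^2 = 0$. Let $\pi \colon (\Lin A)_0 \to L$ send a tile to the indicator of its support. Then $\pi\delta(a) = \epsilon(a)\chi_U$ for $a \in A(U)_0$, so $\pi\partial = 0$.
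\end{defn}

\begin{prop}\label{cotangent}
If $A$ is acyclic, then $\Lin A \to L$ is a free resolution.
\begin{proof}
Both definitions make sense with $\cC$ replaced by the poset of non-empty subsets of a finite set $\cQ$. We first show that $\Lin B(\cQ) \to \Z^\cQ$ is a resolution when $B$ is an acyclic tiling algebra of this kind. Let $E(V)$ be the quotient of $B(V)$ by the tilings with at least two tiles. For a singleton, $E(\{q\}) = B(\{q\})$ resolves $\Z$. We claim that $E(V)$ is exact if $|V| \geq 2$.

Filter $B(V)$ by the subcomplexes of tilings with at least $k$ tiles. The $k$th quotient is the direct sum of the complexes $E(V_1) \otimes \dots \otimes E(V_k)$ over the partitions of $V$ into $k$ sets. For $1 < k < |V|$ it is exact, by induction on $|V|$ and the K\"unneth theorem. The subcomplex with $k = |V|$ is $\bigotimes_{q \in V} B(\{q\})$. It resolves $\Z$ through $\epsilon$, as does $B(V)$. So the remaining quotient $E(V)$ is exact, as claimed. Now filter $\Lin B(\cQ)$ by the size of the shape. The quotients are sums of the complexes $E(V)$, so the inclusion of $\bigoplus_q E(\{q\})$ is a quasi-isomorphism. This settles the finite case.

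We return to $A$. The map $\pi$ is surjective because every object has a tiling of degree zero. Let $z \in \Lin A(U)$ be a cycle of the augmented complex. The tiles occurring in $dt$ have smaller degree than $t$, so the tiles of $z$ lie in a finite set $\Sigma$ which contains the tiles of $dt$ whenever it contains $t$. Choose a clopen partition $\cQ$ of $U$ such that all their supports are unions of pieces. Then $\Sigma$ generates a tiling algebra over $\cQ$, which we enlarge to an acyclic one $B$.

The inclusion of $\Sigma$ extends to a multiplicative map $\varphi \colon B \to A$ commuting with $d$ and $\epsilon$. Indeed, we send a new generator of degree zero to any tiling of degree zero, and a new generator $e$ of positive degree to any $a$ with $da = \varphi(de)$, which exists because $A$ is acyclic. Then $e \mapsto \delta\varphi(e)$ is a chain map $\Lin B(\cQ) \to \Lin A(U)$ over the inclusion $\Z^\cQ \subseteq \Z[U]$, and it is the identity on the subcomplex spanned by $\Sigma$. Since $z$ is a boundary in $\Lin B(\cQ)$, it is a boundary in $\Lin A(U)$.
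\end{proof}
\end{prop}

\begin{prop}\label{hurewicz}
Let $m \geq 1$ and let $A$ be $(m-1)$-acyclic. Then $\Lin A \to L \to 0$ is exact in degrees less than $m$, and $\delta$ induces isomorphisms $\H_m(A(U)) \cong \H_m(\Lin A(U))$. If the $\cC$-module $\H_m(\Lin A)$ is finitely generated, then $A$ can be made $m$-acyclic by adjoining finitely many generators of degree $m+1$.
\begin{proof}
Embed $A$ in an acyclic $A'$ using new generators of degree at least $m+1$. Consider the surjective chain map
\[ \delta \colon A'(U)/A(U) \to \Lin A'(U)/\Lin A(U). \]
Both sides vanish in degrees at most $m$. In degree $m+1$, the left side is the direct sum of the groups $t \cdot A(U \setminus \operatorname{supp} t)_0$ over the new tiles $t$ of degree $m+1$, and $\delta(ta) = \epsilon(a) t$. If $\epsilon(a) = 0$ then $a = db$ with $b$ in $A$, because $m \geq 1$, and $ta = \pm d(tb)$ modulo $A(U)$. So the kernel of $\delta$ in degree $m+1$ consists of boundaries, and $\delta$ is an isomorphism on $\H_{m+1}$. The first two claims follow from Proposition \ref{cotangent} and the long exact sequences.

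Suppose that cycles $z_i \in A(V_i)_m$ give generators $\delta(z_i)$ of $\H_m(\Lin A)$. For an embedding $f \colon V_i \to U$ and a degree zero tiling $a$ of $U \setminus \ran(f)$, we have $\delta(fz_i \cdot a) = f\delta(z_i)$. Hence the cycles $fz_i \cdot a$ span $\H_m(A(U))$. They become boundaries when we adjoin generators $e_i$ with $de_i = z_i$.
\end{proof}
\end{prop}

Even with finitely many generators, $A(U)$ has infinitely many orbits of tilings. To control these we include generators which merge tiles.

\begin{defn}[Finite tiling algebra]
Suppose that $\H_0(G)$ is finitely generated. Choose objects $V_0, \dots, V_l$ whose classes generate it as a monoid, with $[V_0] = 0$, and take degree zero generators $x_i$ of shape $V_i$. Call $\mu \in \N^{l+1}$ \textit{null} if $\sum_i \mu_i[V_i] = 0$. By Dickson's lemma there are finitely many minimal non-zero null vectors. For each sum $\mu$ of two of them, not necessarily distinct, Lemma \ref{basics}(2) gives a tiling $\tau_\mu$ of $V_0$ with $\mu_i$ tiles of type $x_i$. Take a degree one generator $y_\mu$ of shape $V_0$ with
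\[ dy_\mu = \tau_\mu - x_0. \]
A tiling algebra is \textit{finite} if it is obtained from this one by adjoining finitely many generators of positive degree.
\end{defn}

\begin{prop}\label{morse}
Let $m \geq 1$ and let $A$ be a finite $(m-1)$-acyclic tiling algebra. Then every $\F(U)$ is of type $\FP_m$. If $\F(U)$ is of type $\FP_{m+1}$, then $\H_m(A(U))$ is a finitely generated $\F(U)$-module.
\begin{proof}
Give $x_i$ weight $1$ and $y_\mu$ weight $|\mu| = \sum_i \mu_i \geq 2$, and let the weight of a tiling be the sum of the weights of its tiles. By induction on degree, give each remaining generator $e$ a positive integer weight greater than that of every tiling in $de$. The tilings of weight at most $w$ span a subcomplex $C^w \subseteq A(U)$. Two tilings with the same number of tiles of each type lie in one $\F(U)$-orbit, and the stabiliser of a tiling is finite. Each term of $C^w$ is thus a finite sum of modules induced from sign characters of finite subgroups, and so is of type $\FP_\infty$. It suffices to show that $C^w/C^{w-1}$ has no homology in degrees at most $m+1$ for all large $w$. For then $C^w \to A(U)$ is an isomorphism on homology in degrees at most $m$ for large $w$, and Schanuel's lemma applied to $C^w$ gives both claims.

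In $C^w/C^{w-1}$ the differential only replaces a tile $fy_\mu$ by the tiles of $f\tau_\mu$. Making all such replacements in a tiling produces a tiling $\theta$ with no $y$-tiles, and the complex is a direct sum over these $\theta$. Call $fy_\mu$ a \textit{block} of $\theta$ if all the tiles of $f\tau_\mu$ belong to $\theta$. Let $\Delta_\theta$ be the flag complex whose simplices are the sets of blocks with pairwise disjoint supports. The summand for $\theta$ is the augmented chain complex of $\Delta_\theta$, with the $i$-simplices in degree $|\theta|+i+1$. So we need only show that $\widetilde\H_i(\Delta_\theta) = 0$ for $i \leq m$ when $|\theta| \leq m+1$ and $w$ is large.

Such a $\theta$ has at most $m+1$ tiles of positive degree. If $\nu \in \N^{l+1}$ counts its $x$-tiles, then $w - |\nu|$ is bounded and $\sum_i \nu_i[V_i]$ lies in a finite set independent of $w$. By Dickson's lemma, $\nu$ is a vector of bounded size plus a sum of minimal null vectors. Any set of $x$-tiles counted by one of our vectors $\mu$ has the form $f\tau_\mu$. Hence $\theta$ has $q$ pairwise disjoint blocks, where $q \to \infty$ as $w \to \infty$, uniformly in $\theta$.

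We finish as in \cite{BF19}. Each block meets at most $c = \max|\mu|$ of the $q$ chosen ones. If $q > c(m+1)$, the closed stars of the chosen blocks therefore cover the $m$-skeleton of $\Delta_\theta$. Every intersection of these stars is a cone, so their union is contractible by the nerve theorem. The required homology vanishes.
\end{proof}
\end{prop}

\begin{lem}\label{start}
If $\H_0(G)$ and $\F(G)$ are finitely generated, then there is a finite $0$-acyclic tiling algebra.
\begin{proof}
All tilings in this proof have degree zero. Every object has one, by Lemma \ref{basics}(2), and we must make any two tilings of an object homologous. Up to isomorphism there are finitely many pairs $(V,\tau)$ with $\tau$ a tiling of $V$ by one or two tiles. For each pair, and each $g$ in a finite generating set of $\F(V)$, adjoin a generator with differential $g\tau - \tau$. The homology class of a tiling of $U$ is now fixed by $\F(W \cup W')$ for any supports $W$, $W'$ of its tiles, and hence by $\F(U)$, by Lemma \ref{basics}(4). It thus depends only on the vector in $\N^{l+1}$ which counts the tiles.

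Declare two vectors equivalent if they count tilings of isomorphic sets. This is a congruence on $\N^{l+1}$, so it is finitely generated by R\'edei's theorem. For each generating pair, adjoin a generator whose differential is the difference of two corresponding tilings of one object.
\end{proof}
\end{lem}

\begin{thm}\label{main}
The three conditions of Theorem \ref{A} are equivalent. They imply that $\F(U)$ is of type $\FP_n$ for every object $U$.
\begin{proof}
Corollary \ref{BE} shows that (ii) and (iii) are equivalent. Assume (i) or (ii). By Corollary \ref{BE}, Proposition \ref{degree one} and Lemma \ref{start}, there is a finite $0$-acyclic tiling algebra. Suppose that $A$ is finite and $(m-1)$-acyclic, with $1 \leq m < n$. By Proposition \ref{hurewicz}, the terms of $\Lin A$ up to degree $m$ begin a free resolution of $L$. We claim that the module $Y$ of $m$-cycles is finitely generated.

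Under (ii) this is Schanuel's lemma. Under (i), the $\F(G)$-module $\H_m(\Lin A(X)) \cong \H_m(A(X))$ is finitely generated by Proposition \ref{morse}. The boundaries and finitely many cycles therefore generate a submodule $Y' \subseteq Y$ with $(Y/Y')(X) = 0$. Proper embeddings factor through $X$, so Lemma \ref{torsion} proves the claim.

By Proposition \ref{hurewicz} we can enlarge $A$ to a finite $m$-acyclic algebra. We eventually reach a finite $(n-1)$-acyclic algebra. Then every $\F(U)$ is of type $\FP_n$ by Proposition \ref{morse}, and $L$ is of type $\FP_n$ by Proposition \ref{hurewicz}.
\end{proof}
\end{thm}

\begin{cor}\label{permanence}
Let $G$ and $G'$ be as in Theorem \ref{A}, and suppose that $G$ satisfies (i).
\begin{enumerate}
\item If $G'$ is Morita equivalent to $G$, then $G'$ satisfies (i).
\item If $G'$ satisfies (i), then so does $G \times G'$.
\item If $\H_n(G;M) = 0$ for every module $M$, then $\F(G)$ is of type $\FP_\infty$.
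\end{enumerate}
\begin{proof}
In (1), $G'$ is the restriction of $\cG$ to an object of $\cC$. For (2), let $\boxtimes$ be the bifunctor which preserves colimits in each variable and has $P_V \boxtimes P_{V'} = P_{V \times V'}$. By (\ref{flat}), $L_B \boxtimes L_{B'} = L_{B \otimes B'}$ for free modules $B$ and $B'$. So $\boxtimes$ takes the flat resolutions in the proof of Proposition \ref{tor} to a resolution of the module $L$ of $G \times G'$. It therefore does the same for any free resolutions, and we choose these finitely generated up to degree $n$. In (3), let $P_\bullet$ be such a resolution for $G$. The cokernel of $P_n \to P_{n-1}$ is flat by Proposition \ref{tor} and finitely presented, hence projective. So $L$ is of type $\FP_\infty$.
\end{proof}
\end{cor}

\section{Transformation groupoids}

Let $G = H \ltimes X$. If $G$ is expansive, then the finitely many group elements appearing in the generating bisections generate $H$, and the translates of some finite clopen partition $\cP$ separate the points of $X$. By Proposition \ref{degree one} and Theorem \ref{main}, both sides of Theorem \ref{B} therefore imply that $H$ is finitely generated and that such a partition exists. We fix any such $\cP$, which presents $X$ as a subshift, and a left invariant word metric on $H$. For $T \subseteq X$ put
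\[ D(T) = \{ h \in H \mid T \text{ is not contained in one member of } h\cP \}. \]

\begin{defn}[Uniform coarse acyclicity]
For $r \in \N$ and $\sigma \in H^{k+1}$, let $c_r(\sigma)$ be the set of elements within distance $r$ of every entry of $\sigma$. For $D \subseteq H$, let $\Delta_r(D)$ be the chain complex spanned by the tuples $\sigma$ such that $c_r(\sigma)$ meets $D$, with the simplicial differential. A family of subsets $D$ is \textit{uniformly coarsely $m$-acyclic} if for each $r$ there is $R \geq r$ such that $\widetilde\H_i(\Delta_r(D)) \to \widetilde\H_i(\Delta_R(D))$ is zero for all $D$ in the family and $-1 \leq i \leq m$.
\end{defn}

By Brown's criterion \cite{Bro87}, $H$ is of type $\FP_n$ if and only if the single set $H$ is coarsely $(n-1)$-acyclic. We call a direct sequence of complexes \textit{$n$-null} if for each $r$ there is $R$ such that the map from stage $r$ to stage $R$ vanishes on homology in degrees at most $n$. A family of sequences is \textit{uniformly} $n$-null if $R$ can be chosen for the whole family.

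A \textit{local presheaf} is a contravariant functor from the poset of non-empty clopen subsets of $X$ to abelian groups. For a local presheaf $N$ put
\[ C_r(N)_k = \bigoplus_{\sigma \in H^{k+1},\ c_r(\sigma) \neq \emptyset} N\Big(\bigvee_{h \in c_r(\sigma)} h\cP\Big). \]
Deleting an entry of $\sigma$ or increasing $r$ refines the partition. We thus obtain a direct sequence of chain complexes, whose limit $C_\infty(N)$ has terms $\Z[H^{k+1}] \otimes N^\sharp$. Let $\Theta_r(N)$ be the mapping cone of $C_r(N) \to C_\infty(N)$. It is exact in $N$ and commutes with direct limits.

If $N$ is a presheaf on $\cC$, then $H$ acts on these complexes and freely permutes the summands. Each term of the coinvariants $C_r(N)_H$ is a finite sum of values of $N$. Hence $C_r(N)_H = N \otimes_\cC K_r$ for a complex $K_r$ of finitely generated free modules. The limit $K_\infty$ is a flat resolution of $L$, because $K_\infty(W)$ computes the homology of $H$ with coefficients in $N_W^\sharp = \Z[W] \otimes \Z[H]$. We write $M(\Omega) = \varinjlim_{W \subseteq \Omega} M(W)$ for a module $M$, and $N_\Omega = \varinjlim_{W \subseteq \Omega} N_W$.

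\begin{lem}\label{brown}
If $L$ is of type $\FP_n$, then the sequences $\Theta_r(N)_H$, for all presheaves $N$, are uniformly $n$-null. Conversely, if $\Theta_r(N_\Omega)_H$ is $n$-null, then $L$ is of type $\FP_n$.
\begin{proof}
For any family of presheaves, $\varinjlim_r \prod_j \H_i(N_j \otimes_\cC K_r) = \Tor_i^\cC(\prod_j N_j, L)$. If $L$ is of type $\FP_n$, Corollary \ref{BE} gives $\varinjlim_r \prod_j \H_i(\Theta_r(N_j)_H) = 0$ for $i \leq n$. This rules out a sequence of classes at one stage surviving to arbitrarily late stages, and proves the first claim.

For the converse, the hypothesis says that the homology of the augmented complex $K_r(\Omega) \to L(\Omega) \to 0$ in degrees $-1, \dots, n-1$ dies at some stage $R$. Let $P_\bullet \to L$ be a free resolution, finitely generated up to degree $m$, where $-1 \leq m < n$. Let $Y$ be the module of $m$-cycles of the augmented complex. We find a finitely generated $Y' \subseteq Y$ with $Y'(\Omega) = Y(\Omega)$.

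For $m=-1$ take the image of $(K_R)_0$ in $L$. For $m \geq 0$, there are chain maps $u \colon P_{\leq m} \to K_r$, for some $r$, and $v \colon K_R \to P_\bullet$ over the identity of $L$. The composite $P_{\leq m} \to P_\bullet$ is homotopic to the inclusion, through a homotopy $\eta$. If $z \in Y(\Omega)$, then $uz = \partial a$ in $K_R(\Omega)$ for some $a$, and so $z = \partial(va - \eta z)$. We take $Y' = \partial(v(K_R)_{m+1} + \eta P_m)$.

Each element of $(Y/Y')(V)$ now dies in some $W \supseteq V$. Every proper embedding of $V$ extends to $W$, so it kills that element. By Lemma \ref{torsion}, $L$ is of type $\FP_{m+1}$, and we conclude by induction.
\end{proof}
\end{lem}

\begin{thm}\label{actions}
The module $L$ of $H \ltimes X$ is of type $\FP_n$ if and only if conditions (a) and (b) of Theorem \ref{B} hold and the sets $D(T)$, for finite $T$ with $|T| \geq 2$, are uniformly coarsely $(n-2)$-acyclic.
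\begin{proof}
For a non-empty closed set $T \subseteq X$, let $\Z_T$ be the local presheaf with value $\Z$ on sets containing $T$ and $0$ on all others. Then $C_r(\Z_T) = \Delta_r(H)/\Delta_r(D(T))$. If $T$ is a point, then $\H_i(\Theta_r(\Z_T)) = \widetilde\H_{i-1}(\Delta_r(H))$. Otherwise $\Z_T^\sharp = 0$ and $\H_i(\Theta_r(\Z_T)) = \H_{i-1}(C_r(\Z_T))$. For infinite $T$, the set $D(T)$ is the directed union of the $D(T')$ with $T' \subseteq T$ finite. By the long exact sequence of the pair, (a) and the condition on disagreement sets are together equivalent to
\begin{equation}\label{star}
\text{the sequences } \Theta_r(\Z_T) \text{ are uniformly $n$-null},
\end{equation}
whether $T$ ranges over the finite or over the closed non-empty sets.

Suppose that $L$ is of type $\FP_n$. Then (b) holds by Corollary \ref{BE}. For finite $T$, let $N(U)$ be free abelian on the tuples $(g_t)_{t \in T}$ of arrows with $\src(g_t) = t$ and $\ran(g_t) \in U$, made into a presheaf as in Proposition \ref{degree one}. As a local presheaf, $N$ is a direct sum indexed by $H^T$. The constant tuples give the $H$-invariant summand $\bigoplus_{h \in H} \Z_{hT}$. So $\Theta_r(\Z_T)$ is a summand of $\Theta_r(N)_H$, naturally in $r$, and Lemma \ref{brown} gives (\ref{star}).

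Now assume (b) and (\ref{star}). Let $\Lambda$ be the commutative ring with a $\Z$-basis $e_q$ indexed by the non-empty clopen sets $q \subseteq X$, where $e_q e_{q'} = e_{q \cap q'}$ and $e_\emptyset = 0$. Fix an object $W$, and let $B$ be free abelian on the embeddings of non-empty clopen subsets of $X$ into $W$. It is a $\Lambda$-module, with $e_q$ acting by restriction to $q$ and empty restrictions read as $0$. Define a local presheaf by $\widetilde N(q) = e_q B$, with restriction to $q'$ given by multiplication by $e_{q'}$.

In the localisation at a maximal ideal $\mathfrak m \subseteq \Lambda$, each $e_q$ becomes $0$ or $1$. The sets $q$ for which it becomes $1$ form a proper filter, so they are the clopen neighbourhoods of a non-empty closed set $T$. Therefore
\[ \Theta_r(\widetilde N)_{\mathfrak m} \cong \Theta_r(\Z_T) \otimes B_{\mathfrak m}, \]
naturally in $r$, and $B_{\mathfrak m}$ is torsion-free. A map of $\Lambda$-modules vanishes if all its localisations do. By (\ref{star}), the sequences $\Theta_r(\widetilde N)$ are $n$-null, uniformly in $W$.

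Let $N'_W$ be the kernel of the augmentation from $N_W$ to the constant presheaf $\Z$. Choose an embedding $\iota$ of $X$ with range disjoint from $W$, and put $W^+ = W \cup \ran(\iota)$. As a map of local presheaves, the inclusion $N'_W \to N'_{W^+}$ is the composite of the inclusion $N'_W \to \widetilde N$ with
\[ \widetilde N(q) \to N'_{W^+}(q), \qquad f \mapsto \big(f \cup \iota|_{q \setminus \src(f)}\big) - \iota|_q. \]
Passing to the limit over $W$, we see that $\Theta_r(N'_\Omega)$ is $n$-null. Its terms are induced $H$-modules, so there is a natural first quadrant spectral sequence
\[ \H_i\big(H; \H_j(\Theta_r(N'_\Omega))\big) \Longrightarrow \H_{i+j}\big(\Theta_r(N'_\Omega)_H\big). \]
Composing $n+1$ connecting maps which vanish on this page for $j \leq n$, we find that $\Theta_r(N'_\Omega)_H$ is $n$-null.

Finally, the homology of $\Theta_r(\Z)_H$ is finitely generated in degrees at most $n$ by (b), and its direct limit is zero. So this sequence is $n$-null too. The exact sequence $0 \to N'_\Omega \to N_\Omega \to \Z \to 0$ shows that $\Theta_r(N_\Omega)_H$ is $n$-null, and Lemma \ref{brown} completes the proof.
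\end{proof}
\end{thm}

\begin{rmk}
Localising $\Lambda$ amounts to identifying a semilattice ring with the ring of functions on its space of filters. The same identification underlies the homology computation for inverse semigroups which closes \cite{Mil23}.
\end{rmk}

\begin{example}[Degree two and free groups]
A family of non-empty sets is uniformly coarsely $0$-acyclic exactly when there is $R$ such that each member is connected by steps of length at most $R$. For disagreement sets it is enough to test pairs. Indeed, for $x \in T$ we have $D(T) = \bigcup_{y \in T \setminus \{x\}} D(\{x,y\})$, and two sets $D(\{x,y\})$ and $D(\{x,z\})$ either meet or have union $D(\{y,z\})$.

If $H$ is free then $\H_2(G;M) = \H_2(H;M) = 0$ for all $M$. So for a purely infinite minimal subshift over a finitely generated free group, with $\H_0(G)$ and $\H_1(G)$ finitely generated, Corollary \ref{permanence} gives a dichotomy. If such an $R$ exists then $\F(G)$ is of type $\FP_\infty$. Otherwise $\F(G)$ is finitely generated but not of type $\FP_2$.
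\end{example}

\section{Twisted Brin--Thompson groups}

Let $H$ act faithfully on a non-empty countable set $S$, and so on $X = (\{0,1\}^\N)^S$ by permuting coordinates. For $s \in S$ and $a \in \{0,1\}$, let $p_{s,a} \colon X \to X$ prefix the letter $a$ to the coordinate $s$. These maps generate a monoid $M_0 \cong \bigoplus_S \{0,1\}^*$, and the sets $mX$ with $m \in M_0$ are called \textit{bricks}. The monoid $M = M_0 \rtimes H$ acts faithfully on $X$. Let $G$ be the groupoid of germs of the maps $m m_0^{-1}$ with $m \in M$ and $m_0 \in M_0$. Then $\F(G)$ is the group $SV_H$ of \cite{BZ22}. Every clopen set is a disjoint union of bricks, each isomorphic to $X$. So $G$ is purely infinite and minimal, and $\H_0(G) = 0$ because $[X] = 2[X]$.

Let $\Gamma = (\bigoplus_S \Z) \rtimes H$, with $t_s$ generating the $s$th copy of $\Z$. Define $c \colon M \to \Gamma$ by $c(p_{s,a}) = t_s$ and $c(h) = h$. The element $c(m)c(m_0)^{-1}$ does not change when $mm_0^{-1}$ is restricted to a smaller brick, so $c$ extends to a cocycle on $G$, and then on $\cG$. This cocycle appears in \cite[Section 2]{Zar24}, where the idea is credited to Belk.

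The monoid $M$ acts on the right of $P_X$ by precomposition, and $H$ acts freely on each basis $\cC(X,U)$. The elements $\theta_s = p_{s,0} + p_{s,1} \in \Z[M]$ commute and satisfy $h\theta_s = \theta_{hs}h$. Write $E_k = \bigwedge^k \Z[S]$. The Koszul complex $P_X \otimes E_\bullet$ of the elements $1-\theta_s$ therefore descends to a complex $P_X \otimes_H E_\bullet$.

\begin{prop}\label{koszul}
The map $f \mapsto \chi_{\ran(f)}$ makes $P_X \otimes_H E_\bullet$ a resolution of $L$.
\begin{proof}
Fix $U$, and let $\psi \colon P_X(U) \to \Z[U] \otimes \Z[\Gamma]$ send $f$ to the indicator of $\{(\ran(g), c(g)) \mid g \in f\}$. Then $\psi(f\theta_s) = \psi(f)t_s$ and $\psi(fh) = \psi(f)h$. We claim that $\psi$ becomes an isomorphism when the $\theta_s$ are inverted.

Call an embedding $X \to U$ \textit{elementary} if it is given by some $m \in M$ with values in one level $X \times \{i\}$. Its image under $\psi$ is $\chi_{mX \times \{i\}} \otimes c(m)$. These images and their translates by $\bigoplus_S \Z$ span the target. They are also linearly independent, because distinct elementary embeddings with the same value $c(m)$ have disjoint ranges. By compactness, multiplication by a suitable monomial in the $\theta_s$ carries any element of $P_X(U)$ into the span of the elementary embeddings. This proves the claim.

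Each $\theta_s$ acts as the identity on the homology of the Koszul complex, so inverting the $\theta_s$ does not change that homology. By the claim, it is the Koszul homology of the elements $1-t_s$ on $\Z[U] \otimes \Z[\Gamma]$. Hence $P_X(U) \otimes E_\bullet$ resolves $\Z[U] \otimes \Z[H]$. All of these are induced $H$-modules, so taking coinvariants gives a resolution of $\Z[U]$.
\end{proof}
\end{prop}

\begin{thm}\label{twisted}
Let $n \geq 1$. The group $SV_H$ is of type $\FP_n$ if and only if, for $0 \leq k \leq n$, there are finitely many orbits of $k$-element subsets of $S$ and their stabilisers are of type $\FP_{n-k}$. It is of type $\mathrm F_n$ if and only if in addition $H$ is of type $\mathrm F_n$.
\begin{proof}
The $H$-module $E_k$ is the direct sum, over the orbits of $k$-element subsets, of the modules induced from the sign characters of the stabilisers. So the stated condition says that $E_k$ is of type $\FP_{n-k}$ for $0 \leq k \leq n$.

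Suppose that this holds. The functor $P_X \otimes_H -$ is exact and sends $\Z[H]$ to $P_X$, so $P_X \otimes_H E_k$ is of type $\FP_{n-k}$. By Proposition \ref{koszul}, $L$ is of type $\FP_n$. By Theorem \ref{main}, so is $SV_H$.

Conversely, suppose that $SV_H$, and hence $L$, is of type $\FP_n$. For an $H$-module $B$, let $J_B(U)$ be the group of locally constant functions $U \to B$. This is a $\cC$-module, where embeddings act through extension by zero twisted by the cocycle $\cG \to \Gamma \to H$. If $Q_\bullet \to \Z$ is a free resolution over $H$, then $P_X \otimes_H (E_\bullet \otimes Q_\bullet)$ is a free resolution of $L$. So $\Ext^*_\cC(L,J_B)$ is computed by $\Hom_H(E_\bullet \otimes Q_\bullet, J_B(X))$. Here $\theta_s$ acts on $J_B(X)$ by precomposition with the shift in the coordinate $s$.

The inclusion of the constant functions and evaluation at the all-zero point are $H$-maps $B \to J_B(X) \to B$. Their composite is the identity, and they intertwine each $1-\theta_s$ with zero. Thus $\Ext_H^{i-k}(E_k,B)$ is a retract of $\Ext^i_\cC(L,J_B)$, naturally in $B$. For any direct system with $\varinjlim B_j = 0$, we have $\varinjlim \Ext^i_\cC(L,J_{B_j}) = 0$ for $i \leq n$, and so $\varinjlim \Ext^i_H(E_k,B_j) = 0$ for $i \leq n-k$. This is the cohomological form of the Bieri--Eckmann criterion \cite[Theorem 1.3]{Bie81} for $E_k$ to be of type $\FP_{n-k}$.

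Types $\mathrm F_1$ and $\FP_1$ coincide. For $n \geq 2$ we use \cite[Theorem A]{Zar24}: $SV_H$ is finitely presented if and only if $H$ is finitely presented, point stabilisers are finitely generated, and there are finitely many orbits of two-element subsets. The last two conditions are part of our criterion for type $\FP_n$, so the statement about type $\mathrm F_n$ follows.
\end{proof}
\end{thm}

\end{document}
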